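\documentclass[11pt]{amsart}
\usepackage{geometry,amsfonts,amssymb,mathrsfs,bm,hyperref}
\numberwithin{equation}{section}

\newcommand{\Ivol}{\mathrm{Ivol}}
\newcommand{\M}{\bm{M}}
\newcommand{\SM}{\mathrm{SM}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Ii}{\mathcal{I}}
\newcommand{\Cx}{\mathcal{X}}
\newcommand{\Cy}{\mathcal{Y}}
\newcommand{\Cz}{\mathcal{Z}}
\newcommand{\Cb}{\mathcal{B}}
\newcommand{\Ch}{\mathcal{H}}
\newcommand{\Cd}{\mathcal{D}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dv}{\operatorname{div}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}

\begin{document}

\title{On the moduli of canonical models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{canonical models, Iitaka fibration, generalised pairs, period maps, moduli}

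\begin{abstract}
We construct projective moduli spaces for canonical models in every dimension and every non-negative Kodaira dimension. The objects are semi-log canonical generalised pairs whose nef part is given by a rational map. Every family of good minimal models over a smooth base induces a morphism to such a space, although the discriminant and the moduli part jump in families. For families of varieties, this morphism contracts exactly the birationally isotrivial curves.
\end{abstract}
\maketitle

\section{Introduction}
The ground field is $\mathbb{C}$, and all boundaries have rational coefficients.

Let $(X,\Delta)$ be a projective lc pair with $\kappa(K_X+\Delta)=d\geq 0$. It has a good minimal model \cite[Theorem 11.1]{OAI26}. The canonical bundle formula on that model turns the canonical model $Z=\mathrm{Proj}\,R(X,K_X+\Delta)$ into a generalised lc pair $(Z,B_Z+\M_Z)$, and the Iitaka volume is
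$$\Ivol(K_X+\Delta)=(K_Z+B_Z+\M_Z)^d.$$
By \cite{BFMT25}, some multiple $q\M$ is the pullback of $\Oo(1)$ under a rational map $\phi:Z\dashrightarrow P\subset\PP^N$. We call $\phi$ a period map.

Li \cite{Li20} and Jiao \cite{Jia21} studied the conjectures that Iitaka volumes of klt pairs satisfy the DCC, and that their canonical models are bounded once the Iitaka volume is fixed. Jiao and Birkar \cite{Bir21} proved both when the general fibre of the Iitaka fibration has a bounded polarization. The bound on the denominators of $\M$ in \cite{HLS26}, together with \cite{Bir21}, has since removed that hypothesis. Boundedness is the first step towards a moduli space, and in this paper we construct the moduli space.

Two difficulties arise. First, generalised pairs behave badly in families: boundedness of lc models and invariance of plurigenera both fail for them \cite{BH22}. Second, the divisors $B_Z$ and $\M_Z$ do not vary continuously, even when $X$ moves in a smooth family.

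\begin{exam}\label{example}
Consider the elliptic surfaces $y^2=x^3+ax+b$ over $Z=\PP^1$, where $a,b$ are forms of degrees $4k,6k$ and $k\geq3$. The period map is the $j$-invariant and $q=12$. In general $B_Z=0$ and $\deg \M_Z=k$. When $a$ and $b$ acquire a common simple zero $z$, the surface stays smooth, but $B_Z=\frac16z$ and $\deg\M_Z=k-\frac16$.
\end{exam}

Both difficulties disappear if we remember the period map and do not fix the degrees of $B_Z$ and $\M_Z$ separately.

\begin{defn}\label{def stable}
Fix integers $d\geq0$ and $q\geq2$, a rational number $v>0$, and a reduced closed subscheme $P\subset\PP^N$ with $N\geq1$. A \emph{stable rational map} of type $(d,q,v,P)$ is a triple $(Z,B,\phi)$ such that
\begin{itemize}
\item $Z$ is a connected demi-normal projective scheme of pure dimension $d$,
\item $B\geq0$, the divisor $qB$ is integral, and no component of $B$ lies in $\mathrm{Sing}\,Z$,
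\item $\phi:Z\dashrightarrow P$ is defined outside a subset of codimension at least two, and
\item if $H_Z$ is the closure of the pullback of a general hyperplane, then $(Z,B+\frac1qH_Z)$ is slc and $K_Z+B+\frac1qH_Z$ is ample of volume $v$.
\end{itemize}
An isomorphism is an isomorphism of schemes which respects $B$ and $\phi$.
\end{defn}

For normal $Z$, the last condition says that $(Z,B+\M_Z)$ is a generalised lc pair with nef part $\M=\frac1q\phi^*\Oo(1)$, and that $K_Z+B+\M_Z$ is ample of volume $v$.

\begin{thm}\label{main moduli}
The stable rational maps of type $(d,q,v,P)$ are the complex points of a reduced proper Deligne--Mumford stack, whose coarse moduli space $\SM(d,q,v,P)$ is projective. Every family of stable rational maps over a reduced base $S$ (Definition \ref{def family}) induces a morphism $S\to\SM(d,q,v,P)$.
\end{thm}

By a \emph{family of good minimal models} we mean a projective locally stable morphism $f:(\Cx,\Delta)\to S$ to a smooth variety, with normal connected fibres, such that $K_\Cx+\Delta$ is semiample over $S$. For instance, a smooth projective family of non-negative Kodaira dimension gives one after running the relative minimal model program \cite{HMX18}. The next theorem makes no assumption on the fibres of the Iitaka fibrations.

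\begin{thm}\label{main families}
Let $f:(\Cx,\Delta)\to S$ be a family of good minimal models, with relative canonical model $\Cz\to S$. There are $(d,q,v,P)$ and a rational map $\phi:\Cz\dashrightarrow P$ with the following properties.
\begin{enumerate}
\item For every $s\in S$, the fibre $Z_s$ is the canonical model of $(X_s,\Delta_s)$, and $\phi$ restricts to a period map $\phi_s$ of it.
\item The assignment $s\mapsto(Z_s,B_{Z_s},\phi_s)$ is a morphism $\mu:S\to\SM(d,q,v,P)$.
\item Suppose that $\Delta=0$ and the fibres have canonical singularities. Then an irreducible curve $C\subset S$ is contracted by $\mu$ if and only if $f$ is birationally isotrivial over $C$.
\end{enumerate}
\end{thm}

Degenerations of $(X_s,\Delta_s)$ to slc minimal models compute the limits of $\mu$. The relative Iitaka volume of a family over a complete curve is the degree of an ample $\Q$-line bundle on $\SM$. Both facts are proved in Proposition \ref{height}.

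In the setting of \cite{Jia21}, one moduli space serves for all pairs at once, and lc singularities are allowed.

\begin{thm}\label{main bounded}
Fix a log bounded class $\mathscr{C}$ of polarized lc Calabi--Yau pairs, a DCC set $\Ii\subset[0,1]\cap\Q$, an integer $n>0$ and a rational number $v>0$. Consider projective lc pairs $(X,\Delta)$ of dimension $n$ with $\mathrm{coeff}\,\Delta\subset\Ii$ and $\Ivol(K_X+\Delta)=v$. Suppose that each comes with a divisor $L$ and a contraction birational to its Iitaka fibration, whose general fibre $(X_g,\Delta_g,L_g)$ lies in $\mathscr{C}$.

Then there are $q$ and $P$, depending only on $\mathscr{C},\Ii,n,v$, such that the following hold.
\begin{enumerate}
\item Each such $(X,\Delta,L)$ determines a period map $\phi:Z\dashrightarrow P$, and hence a point $(Z,B_Z,\phi)$ of the projective scheme $\coprod_{d\leq n}\SM(d,q,v,P)$.
\item Let $(\Cx,\Delta)\to S$ be a family of good minimal models with a line bundle $L$, all of whose members are as above. Then this point depends algebraically on $s$ along each piece of a stratification of $S$. No stratification is needed if the general Iitaka fibre of every member is smooth, with trivial canonical bundle and no boundary.
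\end{enumerate}
\end{thm}

We do not prove that $q$ and $P$ can be chosen independently of the fibres. Already for $d=0$, a uniform $q$ in Theorem \ref{main families} is the effective adjunction problem of \cite{PS09}.

For pairs of general type and $P$ a point, Theorem \ref{main moduli} recovers the moduli of stable pairs \cite{Kol23}, on which our proof rests. Birkar \cite{Bir22} constructed projective moduli of minimal models together with a divisor that is ample on the Iitaka fibres; see also \cite[Corollary 1.3]{HLS26}. Our moduli points involve no such divisor on $X$, and they do not change under flops. Stable \emph{morphisms} from surface pairs were introduced by Alexeev \cite{Ale96}. For $d=1$, Definition \ref{def stable} is close to the quasimaps of \cite{CKM14}, except that we absorb base points into the boundary. Moduli of Calabi--Yau fibrations over curves are studied in \cite{ISZ25,Hat26}.

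The idea of the proof is to use all hyperplanes at once. The incidence divisor of $\phi$ on $Z\times(\PP^N)^\vee$ turns $(Z,B,\phi)$ into an ordinary stable pair of higher dimension, without losing information. This is a projective form of the familiar passage from an ideal $(f_0,\dots,f_N)$ to the hypersurface $\sum u_if_i=0$; see for example \cite{Mus22}. On the product, $B$ and $\phi$ merge into a single divisor, and this divisor does vary continuously. In Example \ref{example} it is $u_0\cdot4a^3+u_1(4a^3+27b^2)=0$. We show that the pairs obtained in this way form a closed subset of the moduli space of stable pairs.

\section{Preliminaries}
\textbf{Notation and conventions}.
We follow \cite{KM98,Kol23}. A stable pair is a connected projective slc pair with ample log canonical divisor. On a demi-normal scheme we only consider divisors with no component in the singular locus.

A flat family of pairs $(\Cx,\Delta)\to S$ over a reduced base is locally stable if $\Delta$ is a rational combination of relative Mumford divisors, $K_{\Cx/S}+\Delta$ is $\Q$-Cartier, and all fibres are slc. It is stable if it is also projective with stable fibres. Over a smooth base, a divisor is relative Mumford as soon as its support contains no generic point and no codimension one singular point of any fibre. Local stability is preserved by base change. Over a smooth curve it means that $(\Cx,\Delta+X_t)$ is slc for every $t$.

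We use the following results.

\begin{thm}[{\cite[Theorem 8.2 and Section 4.6]{Kol23}, \cite{KP17,PX17}}]\label{KSBA}
Fix $n$, $w$ and rational numbers $a_0,\dots,a_R\in(0,1]$. Consider stable pairs $(W,\sum a_jD_j)$ of dimension $n$ and volume $w$, marked by effective integral divisors $D_j$.
\begin{enumerate}
\item They form a proper Deligne--Mumford stack with projective coarse space.
\item The coarse space carries an ample $\Q$-line bundle whose degree on a stable family $(\mathcal{W},\Delta)\to C$ over a smooth projective curve is $(K_{\mathcal{W}/C}+\Delta)^{n+1}$.
\item In a projective family of marked pairs over a reduced base of finite type, the stable fibres are parametrized by finitely many locally closed subsets, over each of which the family is stable.
\end{enumerate}
\end{thm}

\begin{thm}[{\cite[Theorem 1.1]{HMX18}}]\label{HMX}
Stable pairs with fixed dimension, fixed volume and coefficients in a fixed DCC set are log bounded, and their coefficients lie in a finite set.
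\end{thm}

A \emph{Calabi--Yau family} is a projective locally stable morphism $h:(\Cy,\Gamma)\to U$ to a smooth variety, with connected fibres and normal generic fibre, such that $K_{\Cy/U}+\Gamma\sim_{\Q,U}0$. For divisible $m$ we then have $\Oo(m(K_{\Cy/U}+\Gamma))=h^*\lambda_m$, where $\lambda_m$ is a line bundle compatible with base change.

\begin{thm}[{\cite{KX20}, \cite[Theorem 1.14]{Bir22}}]\label{extension}
Let $(\Cy,\Gamma)\to U$ be a Calabi--Yau family and let $x\in U$. After shrinking $U$ around $x$, there are a smooth projective variety $U'$, a Calabi--Yau family over $U'$, an open set $U''\subset U'$, and a proper surjective generically finite morphism $U''\to U$, such that over $U''$ the family is the pullback of $(\Cy,\Gamma)$.
\end{thm}

This is the properness of the moduli stack of stable Calabi--Yau pairs. Near $x$, one marks the fibres by a general relatively ample divisor, and then passes to a finite cover of the stack by a scheme.

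We need the canonical bundle formula as an equality of divisors. Let $h:(X,\Delta)\to V$ be a contraction from a sub-pair with $K_X+\Delta\sim_{\Q,V}0$. Assume that the generic fibre $(F,\Delta_F)$ is lc and $\Delta_F\geq0$. The discriminant $B_V$ has coefficient $1-t_D$ at a prime divisor $D$, where $t_D$ is the lc threshold of $h^*D$ over the generic point of $D$.

Let $\omega$ generate $\Oo_F(m(K_F+\Delta_F))$, and let $\eta$ be a nonzero rational top form on $V$. The equality
\begin{equation}\label{cbf}
\tfrac1m\dv(\omega\otimes\eta^m)+\Delta=h^*\big(\dv\eta+B_V+\M(\omega)_V\big)
\end{equation}
defines $\M(\omega)_V$. Applying it to all projective models of $V$ gives a $\bm b$-divisor $\M(\omega)$, which represents the moduli part. The following facts are in \cite{Amb04,FG14}.
\begin{enumerate}
\item[(M1)] $\M(\omega)$ is $\Q$-Cartier, and depends only on $\omega$ and the crepant birational class of $(F,\Delta_F)$. We have $\M(\omega^k)=\M(\omega)$, and $\M(a\omega)=\M(\omega)+\frac1m\dv a$ for $a\in\mathbb{C}(V)^*$.
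\item[(M2)] $\M(\omega)$ commutes with dominant generically finite base change.
\item[(M3)] If $(X,\Delta)$ is an lc pair, then $(V,B_V+\M_V)$ is a generalised lc pair.
\end{enumerate}
A Calabi--Yau family has zero discriminant, and so does its pullback to any smooth birational model of the base. This gives one more fact.
\begin{enumerate}
\item[(M4)] For a Calabi--Yau family over $U$, the part of $m\M(\omega)$ lying over $U$ is the pullback of the divisor of $\omega$, viewed as a rational section of $\lambda_m$.
\end{enumerate}

\begin{thm}[{\cite{BFMT25}}]\label{BFMT}
Some positive multiple of $\M(\omega)$ descends to a base point free divisor on a projective model of $V$.
\end{thm}

\section{The incidence pair}
Fix $(d,q,v,P)$ and put $c=1/q\leq1/2$. Let $\Pi=(\PP^N)^\vee$. A point $u\in\Pi$ gives a linear form $\ell_u$ on $\PP^N$, up to scale. We write $\ell=\sum u_ix_i$ for the universal form.

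Choose hyperplanes $\Lambda_1,\dots,\Lambda_R\subset\Pi$ in general position, where $R=2N(N+2)$, and set
$$\Theta=\frac1{2N}\sum_{j=1}^R\Lambda_j.$$
Then $K_\Pi+\Theta\sim_\Q\Oo(1)$. For \emph{every} hyperplane $\Lambda\subset\Pi$, the divisor $\Theta+c\Lambda$ has multiplicity at most $\frac12+c\leq1$ at each point. Hence
\begin{equation}\label{theta}
(\Pi,\Theta+c\Lambda)\text{ is lc for every hyperplane }\Lambda.
\end{equation}

Let $(Z,B,\phi)$ satisfy the first three conditions of Definition \ref{def stable}, and let $Z^\circ$ be the domain of $\phi$. For general $u$, let $H_{Z,u}$ be the closure of the divisor $(\phi^*\ell_u=0)$. Put $W=Z\times\Pi$, with projections $p:W\to Z$ and $g:W\to\Pi$. Let $\Ch$ be the closure in $W$ of the divisor $(\phi^*\ell=0)\subset Z^\circ\times\Pi$. Over $Z^\circ$, it is a bundle of hyperplanes.

\begin{defn}
The \emph{incidence pair} of $(Z,B,\phi)$ is $(W,\Delta_W)$, where
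$$\Cd=q\,p^*B+\Ch,\qquad\Delta_W=c\,\Cd+g^*\Theta.$$
It is marked by $\Cd$ and by $g^*\Lambda_1,\dots,g^*\Lambda_R$.
\end{defn}

The marking remembers only the sum $\Cd$, and not its two summands. For a fixed general $a\in\Pi$, the quotient $\phi^*(\ell/\ell_a)$ is a rational section of $g^*\Oo(1)$, and
\begin{equation}\label{formula D}
\Cd=p^*(qB+H_{Z,a})+\dv\phi^*(\ell/\ell_a).
\end{equation}
It follows that
\begin{equation}\label{formula K}
K_W+\Delta_W\sim_\Q p^*(K_Z+B+cH_{Z,a})+(1+c)\,g^*\Oo(1).
\end{equation}

\begin{lemma}\label{slc}
The pair $(W,\Delta_W)$ is slc if and only if $(Z,B+cH_{Z,u})$ is slc for general $u$. The triple $(Z,B,\phi)$ is a stable rational map of type $(d,q,v,P)$ if and only if $(W,\Delta_W)$ is a stable pair of volume
$$w=\binom{d+N}{N}(1+c)^Nv.$$
\end{lemma}
\begin{proof}
The second statement follows from the first and \eqref{formula K}. If $(W,\Delta_W)$ is slc, then so is the general fibre of $g$, and this fibre is $(Z,B+cH_{Z,u})$.

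Conversely, assume that $(Z,B+cH_{Z,u})$ is slc for general $u$. The scheme $W$ is demi-normal, and $K_W+\Delta_W$ is $\Q$-Cartier by \eqref{formula K}.

Let $\nu:Z'\to Z$ be a resolution of the normalization on which $\phi$ becomes a morphism. We choose it so that the exceptional divisors and the strict transforms of $B$ and of the conductor form an snc divisor $\Sigma$. For general $u$, write
$$K_{Z'}+B'+cH_{Z',u}=\nu^*(K_Z+B+cH_{Z,u}).$$
The divisor $H_{Z',u}$ is the strict transform of $H_{Z,u}$, and it has no component in $\Sigma$. Hence $B'$ is supported on $\Sigma$, and $B'\leq\Sigma$.

Let $\Ch'\subset Z'\times\Pi$ be the incidence divisor of $\phi\circ\nu$, and put
$$\Delta'=B'\times\Pi+c\,\Ch'+Z'\times\Theta.$$
By \eqref{formula K} and its analogue on $Z'$, the divisor $K_{Z'\times\Pi}+\Delta'$ is $\Q$-linearly equivalent to the pullback of $K_W+\Delta_W$. The two agree away from the exceptional divisors. By the negativity lemma, $\Delta'$ is the crepant pullback of $\Delta_W$.

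Fix $z\in Z'$, and choose local coordinates $t_1,\dots,t_d$ with $\Sigma\subset(t_1\cdots t_d=0)$. The divisor $\Ch'$ meets $\{z\}\times\Pi$ in a hyperplane. By \eqref{theta} and $d$ applications of inversion of adjunction \cite{Kwk07}, the pair
$$\big(Z'\times\Pi,\ (t_1\cdots t_d=0)+c\,\Ch'+Z'\times\Theta\big)$$
is lc near $\{z\}\times\Pi$. Thus $(Z'\times\Pi,\Delta')$ is sub-lc, and $(W,\Delta_W)$ is slc.
\end{proof}

\begin{lemma}\label{isom}
The isomorphisms between the marked incidence pairs of two stable rational maps are exactly the maps $\psi_0\times\mathrm{id}_\Pi$, where $\psi_0$ is an isomorphism of stable rational maps.
\end{lemma}
\begin{proof}
Let $\psi:W\to W'$ be an isomorphism of marked pairs. The morphisms $g$ and $g'\circ\psi$ pull back each $\Lambda_j$ to the same divisor. Identify the two pullbacks of $\Oo(1)$. Since $H^0(W,\Oo_W)=\mathbb{C}$, the two pullbacks of the equation of $\Lambda_j$ differ by a scalar $e_j$.

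The equations of $\Lambda_1,\dots,\Lambda_{N+1}$ form a basis, and their pullbacks are linearly independent. The equation of $\Lambda_{N+2}$ is a combination of them in which every coefficient is nonzero. Hence $e_1=\dots=e_{N+2}$, and so $g'\circ\psi=g$.

By \eqref{formula K}, $p$ is the contraction defined by the semiample class $K_W+\Delta_W-(1+c)g^*\Oo(1)$, and the same holds for $p'$. Thus $\psi=\psi_0\times\mathrm{id}$.

The components of $\Cd$ which dominate a component of $Z$ make up $\Ch$, and the others make up $q\,p^*B$. The fibre of $\Ch$ over a general point $z$ is the hyperplane dual to $\phi(z)$. So $\psi_0$ respects $B$ and $\phi$. The converse is clear.
\end{proof}

\begin{defn}\label{def family}
A \emph{family of stable rational maps} over a reduced scheme $S$ consists of a flat projective morphism $\Cz\to S$ and a relative Mumford divisor $\Cd$ on $\Cz\times\Pi$. We require that $(\Cz\times\Pi,c\,\Cd+g^*\Theta)\to S$ be a stable family whose fibres are incidence pairs of stable rational maps.
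\end{defn}

\section{Boundedness and stable reduction}

\begin{prop}\label{finite type}
There are finitely many families of stable rational maps over smooth varieties such that every stable rational map of type $(d,q,v,P)$ is a fibre of one of them. Each family is obtained by spreading out a stable rational map over the function field of its base.
\end{prop}
\begin{proof}
Let $(Z,B,\phi)$ be given, and let $a\in\Pi$ be general. The stable pairs $(Z,c(qB+H_{Z,a}))$ belong to a moduli stack of finite type. So a fixed multiple of the log canonical divisor embeds $Z$ in a fixed projective space, with $Z$, $qB$ and $H_{Z,a}$ of bounded degree.

The support of $H_{Z,a}$ is cut out by forms of bounded degree, and its multiplicities are at most $q$. Hence there is a form $G$ of bounded degree $e$ with $\dv(G|_Z)\geq H_{Z,a}$, which vanishes at no generic point of $Z$ or of its conductor. The rational sections $G\cdot\phi^*(x_i/\ell_a)$ of $\Oo_Z(e)$ are regular in codimension one, hence regular. If we take $e$ larger than the regularity of $Z$, they lift to forms $G_i$, and $\phi=[G_0:\dots:G_N]$.

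Thus $(Z,B,\phi)$ is described by a point of a scheme of finite type. The point records the Hilbert points of $Z$ and of the components of $B$, the coefficients of $B$, and the forms $G_i$.

Let $T$ be an irreducible component of the closure of the set of points obtained in this way. After shrinking $T$, we may assume the following:
\begin{itemize}
\item $T$ is smooth, and all fibres satisfy the first three conditions of Definition \ref{def stable};
\item the formation of $\Cd$ commutes with passing to fibres.
\end{itemize}
A dense set of fibres have stable incidence pairs of volume $w$. By Theorem \ref{KSBA}(3), the incidence pairs form a stable family over a dense open subset of $T$. By Lemma \ref{slc}, this is a family of stable rational maps. We conclude by Noetherian induction.
\end{proof}

\begin{prop}\label{stable reduction}
Let $T$ be the spectrum of the local ring of a smooth curve at a closed point $0$. Let $(Z,B,\phi)$ be a stable rational map over the generic point of $T$. After a finite base change, it extends to a family of stable rational maps over $T$.
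\end{prop}
\begin{proof}
After each base change we localize at a point over $0$.

\emph{Step 1. We show that one model gives the stable limit for all general hyperplanes.}

By semistable reduction \cite[Theorem 7.17]{KM98}, after a base change there is a regular projective $T$-scheme $\Cz'$ with the following properties:
\begin{itemize}
\item its generic fibre is a resolution of the normalization of $Z$;
\item $\phi$ extends to a morphism $\Cz'\to P$;
\item $Z'_0$ is reduced, and $Z'_0+\Cb'$ has snc support.
\end{itemize}
Here $\Cb'$ is the closure of the sum of the strict transform of $B$, the strict transform of the conductor, and the reduced exceptional divisor.

By Bertini's theorem, there is a dense open set $\Pi^\circ\subset\Pi$ such that for all $u\in\Pi^\circ$:
\begin{itemize}
\item $(Z,B+cH_{Z,u})$ is stable;
\item $H_{\Cz',u}$ has no component in common with $Z'_0+\Cb'$;
\item $(\Cz',\Cb'+cH_{\Cz',u}+Z'_0)$ is lc.
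\end{itemize}
These three properties persist after further base change, and $\Cz'$ remains normal with reduced central fibre.

Fix $a\in\Pi^\circ$. After a further base change, $(Z,B+cH_{Z,a})$ extends to a stable family $(\Cz,\Cb+cH_a)\to T$. For $u\in\Pi^\circ$, let $H_u$ be the closure of $H_{Z,u}$ in $\Cz$. Let $\Cz^\nu$ be the normalization of $\Cz$, with conductor $E$. Consider the two lc pairs
$$(\Cz',\Cb'+cH_{\Cz',a}+Z'_0)\qquad\text{and}\qquad(\Cz^\nu,E+\Cb+cH_a+Z_0).$$
In both, every component of the central fibre has coefficient one. So both have the same log canonical ring over $T$. It consists of the log pluricanonical forms of the generic fibre which have at most logarithmic poles along every divisor over $0$. Thus the second pair is the log canonical model of the first. In particular, $\Cz'\dashrightarrow\Cz^\nu$ is a birational contraction.

Put $f_u=\phi^*(\ell_u/\ell_a)$. On $\Cz'$ we have $H_{\Cz',u}=H_{\Cz',a}+\dv f_u$. Hence $\Cz^\nu$ is also the log canonical model of $(\Cz',\Cb'+cH_{\Cz',u}+Z'_0)$ for every $u\in\Pi^\circ$. It follows that $(\Cz^\nu,E+\Cb+cH_u+Z_0)$ is lc.

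The function $f_u$ is a unit at the generic points of the conductor of $\Cz$, all of which lie on the generic fibre. Pushing forward from $\Cz'$, we therefore obtain
\begin{equation}\label{Hu}
H_u=H_a+\dv f_u\quad\text{on }\Cz.
\end{equation}
So $K_\Cz+\Cb+cH_u$ is $\Q$-Cartier and ample over $T$. We conclude that $(\Cz,\Cb+cH_u)\to T$ is a stable family for every $u\in\Pi^\circ$.

\emph{Step 2. We construct the limit triple.}

Let $\xi$ be a generic point of $Z_0$, or a codimension one singular point of $Z_0$. By local stability, $\xi$ lies in no $H_u$ with $u\in\Pi^\circ$. Since $\Cz$ is $S_2$, equation \eqref{Hu} shows that each $f_u$ is a unit at $\xi$. The forms $\ell_u$ with $u\in\Pi^\circ$ span all linear forms, so $\phi$ is a morphism near $\xi$.

Hence $\phi$ restricts to a rational map $\phi_0:Z_0\dashrightarrow P$ which is defined at all such points $\xi$. At the remaining codimension one points $Z_0$ is regular, so $\phi_0$ is defined there as well.

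By \eqref{Hu}, the integral divisor
$$F=H_u|_{Z_0}-H_{Z_0,u}$$
does not depend on $u\in\Pi^\circ$. It is effective, because a general $H_{Z_0,u}$ contains no given prime divisor. Put $B_0=\Cb|_{Z_0}+cF$. Then $qB_0$ is integral, and
$$B_0+cH_{Z_0,u}=(\Cb+cH_u)|_{Z_0}.$$
By Step 1, $(Z_0,B_0,\phi_0)$ is a stable rational map of type $(d,q,v,P)$.

\emph{Step 3. We check that we have a family.}

Define $\Cd$ on $\Cz\times\Pi$ by \eqref{formula D}, that is,
$$\Cd=p^*(q\Cb+H_a)+\dv\phi^*(\ell/\ell_a).$$
This is an effective relative Mumford divisor. Restricting the formula to the central fibre gives the divisor attached to $(Z_0,B_0,\phi_0)$. The log canonical divisor of $(\Cz\times\Pi,c\,\Cd+g^*\Theta)$ is $\Q$-Cartier by \eqref{formula K}, and both fibres are stable by Lemma \ref{slc}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main moduli}]
Let $\mathcal{K}$ be the stack of Theorem \ref{KSBA} for dimension $d+N$, volume $w$ and coefficients $(c,\frac1{2N},\dots,\frac1{2N})$. Let $K$ be its coarse space, and let $\SM\subset K$ be the set of incidence pairs of stable rational maps.

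By Proposition \ref{finite type}, $\SM$ is the union of the images of finitely many morphisms $T_i\to K$. So every point in the closure of $\SM$ either lies in $\SM$ or is a limit along a curve in some $T_i$. By Proposition \ref{stable reduction} and the separatedness of $K$, such a limit lies in $\SM$. Thus $\SM$ is closed, and hence projective.

Give $\SM$ and its preimage in $\mathcal{K}$ their reduced structures. The preimage is a proper Deligne--Mumford stack, and in characteristic zero its coarse space is $\SM$. By Lemmas \ref{slc} and \ref{isom}, its groupoid of complex points is the groupoid of stable rational maps. Finally, a family over a reduced base $S$ gives a morphism $S\to K$ with image in $\SM$, and this morphism factors through $\SM$.
\end{proof}

\section{Period maps and the moduli part}
The moduli part is not compatible with restriction as a divisor on a fixed model, as Example \ref{example} shows. We prove that its sections are compatible with restriction. A related statement for log smooth families is proved in \cite[Section 6]{Jia21}.

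\begin{defn}
Let $(\Cy,\Gamma)\to U$ be a Calabi--Yau family with normal fibres. Let $\omega_0,\dots,\omega_N$ be sections which generate $\lambda_q$. Put
$$\pi=[\omega_0:\dots:\omega_N]:U\to\PP^N,\qquad\omega_u=\sum u_i\omega_i.$$
We call $(\omega_i)$ a \emph{period system} of degree $q$ if, whenever $\omega_u\neq0$,
\begin{equation}\label{period system}
q\M(\omega_u)=\pi^*(\ell_u=0)
\end{equation}
as $\bm b$-divisors on the projective models of $U$.
\end{defn}

By (M1), it is enough to check \eqref{period system} for one $u$. For the same reason, $(\omega_i)$ is a period system if and only if the monomials of degree $k$ in the $\omega_i$ form a period system of degree $kq$. So we may always replace $q$ by a multiple. We may also add zero sections, and so assume $N\geq1$.

\begin{prop}\label{restriction}
Every Calabi--Yau family $(\Cy,\Gamma)\to U$ with normal fibres has a period system. The pullback of a period system along any morphism $V\to U$ of smooth varieties is again a period system.
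\end{prop}
\begin{proof}
Choose $q$ divisible and a nonzero rational section $\omega$ of $\lambda_q$. By Theorem \ref{BFMT}, we may assume that $q\M(\omega)$ descends to a free divisor on a smooth projective model $\widetilde U$ which dominates a compactification of $U$.

Let $a_0,\dots,a_N\in\mathbb{C}(U)$ be a basis of its sections, and put $\omega_i=a_i\omega$. The divisors $q\M(\omega_i)_{\widetilde U}$ are effective and have no common point. By (M4), the $\omega_i$ are regular on $U$ and generate $\lambda_q$. They satisfy \eqref{period system} by construction.

Now let $(\omega_i)$ be any period system, and let $V\to U$ be a morphism. Condition \eqref{period system} does not change if we shrink $V$. So we may shrink $U$ around a point in the image of $V$, and apply Theorem \ref{extension}. This gives $U''\subset U'$ and a Calabi--Yau family over the projective variety $U'$. After replacing $q$ by a multiple, the line bundle $\lambda'_q$ of this family is defined.

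By (M2), equation \eqref{period system} holds over $U'$. By (M4), it says that the divisors of the $\omega_i$, viewed as rational sections of $\lambda'_q$, pull back on a higher model to effective divisors with no common point. Thus the $\omega_i$ are regular and generate $\lambda'_q$ on all of $U'$.

Choose a subvariety of $V\times_UU''$ which is dominant and generically finite over $V$. Let $V'$ be a smooth projective model of it which maps to $U'$. The family pulled back to $V'$ is a Calabi--Yau family, and the $\omega_i$ generate its line bundle $\lambda_q$ everywhere. By (M4), equation \eqref{period system} holds for $V'$. By (M2) and the injectivity of pullback on $\Q$-Cartier $\bm b$-divisors, it holds for $V$.
\end{proof}

\begin{lemma}\label{base change}
Let $f:(\Cx,\Delta)\to S$ be a family of good minimal models, and let $h:\Cx\to\Cz$ be the contraction to the relative canonical model.
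\begin{enumerate}
\item $\Cz\to S$ is flat, and each $h_s:X_s\to Z_s$ is the contraction to the canonical model of $(X_s,\Delta_s)$.
\item There is an open set $U\subset\Cz$, smooth over $S$ and meeting every $Z_s$, over which $h$ is a Calabi--Yau family with normal fibres.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), let $m\geq1$ be such that $L=m(K_{\Cx/S}+\Delta)$ is Cartier. By Grauert's theorem, it is enough to prove that $h^0(X_s,L_s)$ is constant. For this we may assume that $S$ is a curve. Every lc centre of $(\Cx,\Delta)$ then dominates $S$.

Let $\rho:Y\to\Cx$ be a log resolution, with crepant sub-boundary $\Delta_Y$. Put $E=\lceil-\Delta_Y^{<1}\rceil$, which is effective and exceptional. Then $\Delta_Y+E$ is a boundary, and
$$(\rho^*L+E)-(K_Y+\Delta_Y+E)$$
is semiample over $S$. By \cite[Theorem 6.3]{Fuj11}, the sheaf $R^1(f\rho)_*\Oo_Y(\rho^*L+E)$ is torsion free. It contains $R^1f_*\Oo_\Cx(L)$, by the Leray spectral sequence. So the latter is torsion free, and every section of $L_s$ lifts to a neighbourhood of $X_s$. This proves (1).

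For (2), let $z$ be a general point of $Z_s$. Then $Z_s$ is smooth at $z$, the map $h_s$ is flat over $z$, and its fibre there is a normal lc pair. By (1), $\Cz\to S$ is smooth at $z$. By the fibrewise criterion for flatness, $h$ is flat over a neighbourhood of $z$.

The divisor $K_\Cx+\Delta$ is $\Q$-Cartier, so normality and log canonicity of the fibres are open conditions. Hence $h$ is a Calabi--Yau family with normal fibres near $z$.
\end{proof}

\begin{prop}\label{moduli map}
In the situation of Lemma \ref{base change}, let $U$ be any open set as in (2). Let $(\omega_i)$ be a period system of degree $q\geq2$ over $U$, and let $\phi:\Cz\dashrightarrow P\subset\PP^N$ be the map it defines. Then $\phi$ restricts to a period map $\phi_s$ on every $Z_s$. For each $s$ and general $u$,
\begin{equation}\label{jump}
(qB_\Cz+H_{\Cz,u})|_{Z_s}=qB_{Z_s}+H_{Z_s,u}.
\end{equation}
If $qB_\Cz$ is integral, the triples $(Z_s,B_{Z_s},\phi_s)$ form a family of stable rational maps over $S$.
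\end{prop}
\begin{proof}
Fix $s$ and a point $z\in U\cap Z_s$. By Proposition \ref{restriction}, the $\omega_i$ restrict to a period system for $h_s$ over $U\cap Z_s$. This is the first statement.

Choose $u$ general, so that $\omega_u(z)\neq0$. Let $\eta$ be a rational relative top form on $\Cz/S$ which is a generator at $z$. Then $\sigma=\omega_u\otimes\eta^q$ is a rational relative $q$-canonical form on $\Cx/S$. By \eqref{cbf} and \eqref{period system},
$$\dv\sigma+q\Delta=h^*G,\qquad G=q\dv\eta+qB_\Cz+H_{\Cz,u}.$$
The divisor $G$ is $\Q$-Cartier. Its support misses $z$, since $B_\Cz$ vanishes on $U$. So we may restrict the equality to $X_s$, and we get
$$\dv\sigma_s+q\Delta_s=h_s^*(G|_{Z_s}).$$

On the other hand, \eqref{cbf} and \eqref{period system} for $h_s$ give
$$\dv\sigma_s+q\Delta_s=h_s^*\big(q\dv\eta_s+qB_{Z_s}+H_{Z_s,u}\big).$$
The morphism $\Cz\to S$ is flat with normal fibres, so it is smooth at every codimension one point of $Z_s$. Hence $(\dv\eta)|_{Z_s}=\dv\eta_s$. Comparing the two formulas proves \eqref{jump}.

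Suppose that $qB_\Cz$ is integral. Let $\Cd=q\,p^*B_\Cz+\Ch$ on $\Cz\times\Pi$. It contains no fibre over $S$, so it is a relative Mumford divisor. By \eqref{jump}, each $qB_{Z_s}$ is integral. By \eqref{jump} and \eqref{formula D}, the restriction of $\Cd$ to $Z_s\times\Pi$ is the divisor attached to $(Z_s,B_{Z_s},\phi_s)$.

By (M3) and Bertini's theorem, $(Z_s,B_{Z_s}+cH_{Z_s,u})$ is lc. Its log canonical divisor is $cG|_{Z_s}$, which is ample. Its dimension $d$ and its volume $v$ do not depend on $s$, by flatness. So the fibres of $(\Cz\times\Pi,c\,\Cd+g^*\Theta)\to S$ are stable, by Lemma \ref{slc}. The log canonical divisor of the total space is $\Q$-Cartier by \eqref{formula K}.
\end{proof}

We now allow degenerate fibres.

\begin{prop}\label{height}
There is an ample $\Q$-line bundle $\mathcal{A}$ on $\SM(d,q,v,P)$ with the following property.

Let $(\Cx,\Delta)\to C$ be a projective locally stable family over a smooth projective curve. Assume that its general fibre is normal and connected, of Kodaira dimension $d$ and Iitaka volume $v$, and that $K_\Cx+\Delta$ is semiample over $C$. Let $h:\Cx\to\Cz$ be the induced contraction, and write $K_{\Cx/C}+\Delta\sim_\Q h^*A$. Take a period system of degree $q$ for $h$ over an open subset of $\Cz$, with values in $P$, and assume that $qB_\Cz$ is integral.

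Then the moduli map of the general fibres extends to $\mu:C\to\SM(d,q,v,P)$, the scheme underlying $\mu(t)$ is $Z_t$ for every $t\in C$, and
$$\deg\mu^*\mathcal{A}=A^{d+1}.$$
\end{prop}
\begin{proof}
Fix $t\in C$. The pair $(\Cx,\Delta+X_t)$ is lc. Its discriminant is $B_\Cz+Z_t$, and it has the same moduli part as $(\Cx,\Delta)$. By (M3), the pair $(\Cz,B_\Cz+Z_t+cH_{\Cz,u})$ is lc for general $u$.

Apply the first statement of Lemma \ref{slc} to $(\Cz,B_\Cz+Z_t,\phi)$, for every $t$. It shows that the incidence pair $(\mathcal{W},\Delta_{\mathcal{W}})$ of $(\Cz,B_\Cz,\phi)$ is locally stable over $C$. By \eqref{formula K},
\begin{equation}\label{relative K}
K_{\mathcal{W}/C}+\Delta_{\mathcal{W}}\sim_\Q p^*A+(1+c)\,g^*\Oo(1).
\end{equation}
So the family is stable.

By Proposition \ref{moduli map}, its general fibres are the incidence pairs of the canonical models. Since $\SM$ is closed, every fibre is an incidence pair. The projection to $\Pi$ is determined by the marking, as in Lemma \ref{isom}, and its fibre is $Z_t$. This identifies the scheme underlying $\mu(t)$.

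Finally, \eqref{relative K} gives
$$(K_{\mathcal{W}/C}+\Delta_{\mathcal{W}})^{d+N+1}=\binom{d+N+1}{N}(1+c)^NA^{d+1}.$$
We take for $\mathcal{A}$ the corresponding multiple of the line bundle in Theorem \ref{KSBA}(2).
\end{proof}

\section{Proof of the Main Theorems}

\begin{proof}[Proof of Theorem \ref{main families}]
Choose $U$ as in Lemma \ref{base change}, and a period system over $U$ by Proposition \ref{restriction}. Replace its degree $q$ by a multiple, so that $q\geq2$ and $qB_\Cz$ is integral. Let $P$ be the closure of the image of $U$. Parts (1) and (2) now follow from Lemma \ref{base change}, Proposition \ref{moduli map} and Theorem \ref{main moduli}.

For (3), pull the family back to the normalization of $C$. By Proposition \ref{restriction}, the period system pulls back to a period system. Both conditions in (3) are unchanged by finite base change, so we make such base changes freely. Let $\overline C$ be the smooth compactification of $C$.

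By (M1), the period system and the map $\overline C\to\SM$ do not change if we replace the generic fibre by a crepant birational minimal model.

Suppose that the family is birationally isotrivial. After a base change it is birational over $C$ to $X_0\times C$, where $X_0$ is a good minimal model. Apply Proposition \ref{height} to $X_0\times\overline C$. Here $A^{d+1}=0$. Since $\mathcal{A}$ is ample, $\mu$ is constant on $C$.

Conversely, suppose that $\mu$ is constant on $C$. By semistable reduction and \cite[Theorem 1.1]{HX13}, after a base change there is a locally stable model $\overline f:\overline\Cx\to\overline C$ such that $K_{\overline\Cx}$ is semiample over $\overline C$. Its total space has canonical singularities, and this remains true after finite base change.

The stable family $\mathcal{W}\to\overline C$ of Proposition \ref{height} has constant moduli. So it becomes a product after a finite base change. By \eqref{relative K}, for divisible $m$ the vector bundle
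$$\overline f_*\Oo(mK_{\overline\Cx/\overline C})\otimes H^0\big(\Pi,\Oo(m+mc)\big)$$
is then trivial. Hence $\mathcal{E}_m=\overline f_*\Oo(mK_{\overline\Cx/\overline C})$ is trivial for divisible $m$.

Suppose that some $\mathcal{E}_m$, with $m\geq1$ arbitrary, has positive degree. Then it contains a semistable subbundle $\mathcal{F}$ of positive slope. Multiplication gives a nonzero map $\mathrm{Sym}^k\mathcal{F}\to\mathcal{E}_{km}$, which is impossible for divisible $k$. So $\deg\mathcal{E}_m\leq0$ for all $m$.

The generic fibre has a good minimal model. By \cite[Theorem 1.1]{Kaw85}, we have $\kappa(\det\mathcal{E}_m)\geq\mathrm{Var}(\overline f)$ for some $m$. Therefore $\mathrm{Var}(\overline f)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main bounded}]
Replace the polarizations by a fixed multiple, so that they are very ample without higher cohomology. By \cite[Theorem 1.5]{HMX14}, the coefficients of the fibres lie in a finite set. By \cite[Corollary 1.5]{HLS26}, their indices are bounded.

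Consider all lc Calabi--Yau pairs with these coefficients, indices and degrees, embedded by complete linear systems without higher cohomology. They are parametrized by a constructible set, which is invariant under the relevant projective linear group $G$. Stratify it into finitely many smooth irreducible $G$-invariant varieties $U_j$, each of which carries a universal Calabi--Yau family.

Polarized manifolds with trivial canonical bundle have unobstructed deformations \cite{IM21}, so their locus in the Hilbert scheme is smooth. We take its connected components to be strata.

Choose period systems on the $U_j$, of a common degree $m\geq2$. We claim that they are $G$-invariant. Pull one of them back along an orbit map $G\to U_j$. The family becomes a product, and $\omega_i=a_i\omega$, where $\omega$ is a constant form and $a_i\in\Oo(G)$. We have $\M(\omega)=0$. By Proposition \ref{restriction}, each nonzero $a_i$ has an effective divisor on a compactification of $G$. So $a_i$ is constant, which proves the claim.

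It follows that every polarized Calabi--Yau family whose fibres all lie in $U_j$ carries an induced period system. This system does not depend on a choice of projective coordinates. Let $P$ be the disjoint union of the closures of the images of the $U_j$, placed in independent linear subspaces of one projective space.

Let $(X,\Delta,L)$ be as in the theorem. Its polarized generic fibre lies in exactly one $U_j$, so we obtain a map $\phi:Z\dashrightarrow P$. The generic fibre is crepant birational to the generic fibre of a good minimal model over $Z$. By (M1), $\phi$ is a period map.

By the ACC for lc thresholds \cite{HMX14}, the coefficients of $B_Z$ lie in a DCC set depending only on $n$ and $\Ii$. For general $u$, the pair $(Z,B_Z+\frac1mH_{Z,u})$ is stable of volume $v$. By Theorem \ref{HMX}, the coefficients of $B_Z$ lie in a finite set. Choose a multiple $q$ of $m$ which clears their denominators, and re-embed $P$ by the Veronese map of degree $q/m$. This proves (1).

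For (2), suppose first that the polarized fibres of $h:\Cx\to\Cz$ lie in a single stratum $U_j$ over an open set which meets every $Z_s$. We may take this set inside the set $U$ of Lemma \ref{base change}, and apply Proposition \ref{moduli map} to the induced period system.

The divisor $B_\Cz$ contains no fibre of $\Cz\to S$, so each of its components dominates $S$. Equation \eqref{jump} for general $s$ then shows that $qB_\Cz$ is integral. Hence $s\mapsto(Z_s,B_{Z_s},\phi_s)$ is a morphism on $S$.

If the general Iitaka fibre of every member is smooth, with trivial canonical bundle and no boundary, such an open set exists by our choice of strata. In general it exists over a dense open subset of $S$, and Noetherian induction gives the stratification.
\end{proof}

\end{document}
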